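\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb R_+^2}
\newcommand{\C}{\mathbb C}
\newcommand{\bB}{\mathsf B}
\newcommand{\bA}{\mathsf A}
\newcommand{\bG}{\mathsf G}
\newcommand{\vac}{\mathsf o}
\newcommand{\val}{\operatorname{val}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Dilations of two-parameter noncommutative dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A completely positive contraction can be dilated to an endomorphism.
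The same is known for continuous one-parameter semigroups and for
commuting pairs of normal maps. We settle the corresponding question for
continuous two-parameter semigroups, with no hypothesis on the way in
which the two parameters commute.

Every such semigroup on $\mathcal B(H)$, or on any atomic von Neumann
algebra, dilates to a continuous semigroup of endomorphisms. On the other
hand, we construct a two-parameter Markov semigroup on the hyperfinite
$\mathrm{II}_1$ factor that has no dilation at all. Among the injective
factors with separable predual, the dilation theorem holds precisely for
those of type I.
\end{abstract}
\maketitle

\section{Two parameters}

An irreversible quantum evolution is described by completely positive
maps, and one would like to regard it as a corner of a larger system that
evolves by endomorphisms. For a single map this is always possible.
Arveson \cite{Arv02} showed that a completely positive contraction $\phi$
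of a $C^*$-algebra $A$ determines a unique conditional expectation of
$A*A*\cdots$ onto $A$ that intertwines the shift with $\phi$ and is
multiplicative on the hereditary subalgebra generated by $A$. A quotient
of the free product then contains $A$ as a corner and dilates $\phi$.
His construction uses the fact that any two times are comparable. With
two commuting evolutions this is no longer so, and the expectation of a
product of observables need not be prescribed.

For a commuting pair of maps the theorem fails in the category of
$C^*$-algebras (Remark \ref{cstarRem}), but it holds for normal maps of
von Neumann algebras \cite{Bha98,Sol06}. In this paper both parameters are
continuous. The question of existence in that case was raised by Shalit,
who answered it under an additional hypothesis called strong commutativity
\cite{Sha08,Sha11}.

\begin{defn}
A \emph{CP-semigroup} on a von Neumann algebra $M$ is a family
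$T=\{T_t:t\in\Q\}$ of normal completely positive contractions of $M$ such
that $T_0=\id$, $T_{s+t}=T_sT_t$, and $T_t(a)\to a$ weak$^*$ as $t\to0$
for every $a\in M$. It is a \emph{Markov semigroup} if each $T_t$ is
unital.
\end{defn}

By the usual argument for semigroups on a Banach space,
$t\mapsto\rho\circ T_t$ is then norm continuous for every $\rho\in M_*$.
We order the plane coordinatewise, and inner products are linear in the
second variable.

\begin{defn}\label{dilDef}
A \emph{dilation} of $T$ is a triple $(B,\theta,p)$ consisting of a von
Neumann algebra $B$, a projection $p\in B$ with $pBp=M$, and a semigroup
$\{\theta_t:t\in\Q\}$ of normal $*$-endomorphisms of $B$ such that
\begin{equation}\label{dilEq}
p\,\theta_t(b)\,p=T_t(pbp),\qquad b\in B,\quad t\in\Q.
\end{equation}
The dilation is \emph{continuous} if $\theta$ is itself a CP-semigroup.
\end{defn}

Continuous dilations are the E-dilations of \cite{Sha08}. If $T$ is
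Markov it suffices to require (\ref{dilEq}) for $b\in M$, since that
already forces $\theta_t(p)\ge p$. An algebra is \emph{atomic} if it is a
direct sum of type I factors. We write $R$ for the hyperfinite
$\mathrm{II}_1$ factor, and $\otimes$ for the von Neumann tensor product.

\begin{thm}\label{mainThm}
\begin{enumerate}
\item[(i)] Every CP-semigroup on an atomic von Neumann algebra has a
continuous dilation. For a Markov semigroup, $\theta$ can be taken unital.
\item[(ii)] For every factor $N$ there is a Markov semigroup on
$R\otimes N$ that has no dilation, continuous or not. This remains true if
$B$ is allowed to be any $C^*$-algebra and the $\theta_t$ any
$*$-endomorphisms.
\end{enumerate}
\end{thm}

An injective factor with separable predual that is not of type I is
isomorphic to its tensor product with $R$, by the classification of such
factors \cite{Con76,Haa87}. This gives:

\begin{cor}
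Let $M$ be an injective factor with separable predual. Every CP-semigroup
on $M$ has a dilation if and only if $M$ is of type I.
\end{cor}

Assertion (i) is proved in \S\ref{S:atomic}. The obstruction behind (ii)
is isolated in \S\ref{S:circuits}, the semigroup is constructed in
\S\ref{S:semigroup}, and the proof is completed in \S\ref{S:none}.

\section{Existence for atomic algebras}\label{S:atomic}

We begin by showing that an expectation of the kind used in \cite{Arv02}
produces a dilation, provided that its range is a von Neumann algebra.

\begin{lem}\label{expLem}
Let $T$ be a CP-semigroup on $M$, let $\{\theta_t:t\in\Q\}$ be a semigroup
of $*$-endomorphisms of a $C^*$-algebra $B$, and let $E:B\to M$ be a
completely positive contraction with $E\theta_t=T_tE$. Suppose that $E$ is
multiplicative on a hereditary $C^*$-subalgebra $A\subseteq B$ and that
$E(A)$ is weak$^*$ dense in $M$. Then $T$ has a dilation.
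\end{lem}

\begin{proof}
Extend $\theta_t$ and $E$ to normal maps on $B^{**}$. The relation
$E\theta_t=T_tE$ persists, because $T_t$ is normal. The algebra $A^{**}$ is
a corner of $B^{**}$, and $E$ restricts to a normal $*$-homomorphism of it
onto $M$. Hence there is a central projection $p$ of $A^{**}$ such that $E$
maps $pB^{**}p$ isomorphically onto $M$. Since $E(1-p)=0$, the Schwarz
inequality gives $E(b)=E(pbp)$. If we identify $pB^{**}p$ with $M$, the
relation $E\theta_t=T_tE$ becomes (\ref{dilEq}).
\end{proof}

Taking $A=pBp$, we see that the second sentence of Theorem
\ref{mainThm}(ii) follows from the first. The next observation is taken
from \cite{SS11}.

\begin{lem}\label{cornerLem}
Let $(B,\theta,p)$ be a dilation of $T$, and let $q\in M$ be a projection
with $T_t(q)\ge q$ for all $t$. Then the restriction of $T$ to
$(p-q)M(p-q)$ has a dilation, which is continuous if $\theta$ is.
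\end{lem}

\begin{proof}
From $q\theta_t(q)q=q$ we get $\theta_t(q)\geq q$, so that
$\theta_t(1-q)\le 1-q$. Restrict $\theta$ to $(1-q)B(1-q)$ and use the
projection $p-q$.
\end{proof}

Continuity of a dilation can always be arranged afterwards.

\begin{prop}\label{contProp}
If a Markov semigroup has a dilation, then it has a continuous dilation
by unital endomorphisms.
\end{prop}

\begin{proof}
Let $(B,\theta,p)$ be a dilation, with $B$ acting on $K$. The projections
$p_r=\theta_r(p)$ increase with $r$. Fix $a\in M$. If $\xi\in pK$ has
vector functional $\rho$ and $r'=r+d\ge r$, then
$$
\|(\theta_{r'}(a)-\theta_r(a))\xi\|^2=\rho(T_{r'}(a^*a))+\rho(T_r(a^*a))
-2\re\rho\bigl(T_r(a^*T_d(a))\bigr).
$$
This tends to $0$ when $r$ and $r'$ tend to a common limit. Comparing two
nearby points with their coordinatewise maximum, we find that
$r\mapsto\theta_r(a)p$ is strongly continuous.

Let $r_k$ be the largest point of $2^{-k}\mathbb Z^2$ below $r$. Then
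$\theta_r(a)p_{r_k}=\theta_{r_k}(\theta_{r-r_k}(a)p)$ is strongly continuous
in $r$ on each lattice square. For $\xi\in K$ the function $\|p_r\xi\|^2$
increases in each variable. Its discontinuities form a Borel set meeting
each line of slope $1$ in a countable set, so it is continuous almost
everywhere. Therefore
\begin{equation}\label{aeEq}
\|(p_r-p_{r_k})\xi\|\to0\quad\text{for almost every }r,
\end{equation}
and $r\mapsto\theta_r(a)\xi=\theta_r(a)p_r\xi$ is strongly measurable.
This property of bounded operator functions is preserved by translates,
sums and products. Thus
$$
(\pi(b)f)(r)=\theta_r(b)f(r)
$$
defines a $*$-representation, on $L^2(\Q;K)$, of the $*$-algebra $B_0$
generated by all the $\theta_t(M)$.

Let $f=1_Y\xi$ with $Y$ bounded and measurable. By (\ref{aeEq}),
$\ip f{\pi(a)f}$ is the limit, uniformly for $a$ in the unit ball of $M$, of
$$
\int_Y\ip\xi{\theta_{r_k}(T_{r-r_k}(a))\xi}\,dr .
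$$
The integrand is a piecewise norm continuous function with values in
$M_*$. Hence $\pi$ is normal on $M$. Taking $\xi\in pK$ and
$Y=[0,\eps]^2$ with $\eps\to0$ shows that $\pi$ is faithful on $M$. So the
weak closure $\tilde B$ of $\pi(B_0)$ satisfies
$\pi(p)\tilde B\pi(p)=\pi(M)\cong M$.

The coisometries $(U_tf)(r)=f(r+t)$ satisfy
$U_t\pi(b)U_t^*=\pi(\theta_t(b))$ for $b\in B_0$. It follows that the maps
$y\mapsto U_tyU_t^*$ form a continuous semigroup of normal endomorphisms of
$\tilde B$, and (\ref{dilEq}) passes to the weak closure. These
endomorphisms fix the unit $\sup_r\pi(p_r)$ of $\tilde B$.
\end{proof}

We use Solel's theorem \cite[Theorem 5.13]{Sol06}: two commuting normal
completely positive contractions of a von Neumann algebra have a dilation
in the sense of Definition \ref{dilDef}, with $\mathbb N^2$ in place of
$\Q$.

\begin{proof}[Proof of Theorem \ref{mainThm}(i)]
The formula
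$a\oplus\lambda\mapsto(T_t(a)+\lambda(1-T_t(1)))\oplus\lambda$ defines a
Markov semigroup on the atomic algebra $M\oplus\C$. By Lemma
\ref{cornerLem} with $q=0\oplus1$, we may assume that $T$ is Markov. By
Proposition \ref{contProp}, any dilation will then do.

Consider the directed set of pairs $i=(F,\eps)$, where
$F\subseteq\mathbb R_+$ is finite and $0<\eps<1/3$, and fix an ultrafilter
containing its tails. By Dirichlet's theorem there is an integer
$n_i\ge1$ such that $n_ir$ is within $\eps$ of an integer for each
$r\in F$. For $t\in\Q$ let $[t]_i$ be a point of $\mathbb N^2$ nearest to
$n_it$. For fixed $s,t$ we have $[s+t]_i=[s]_i+[t]_i$ eventually, and
$[t]_i/n_i\to t$.

Let $(B_i,\theta^i,p_i)$ dilate the pair $T_{(1/n_i,0)}$, $T_{(0,1/n_i)}$,
and let $B$ be the $C^*$-ultraproduct of the $B_i$. Put
$$
\theta_t((b_i))=(\theta^i_{[t]_i}(b_i)),\qquad
E((b_i))=\text{weak$^*$-}\lim p_ib_ip_i .
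$$
Then $\theta$ is a semigroup over $\Q$. The norm continuity of
$t\mapsto\rho\circ T_t$ gives $E\theta_t=T_tE$.

Regard $M\subseteq B$ as the constant families. Since $M$ is atomic, the
projections $f\in M$ with $\dim fMf<\infty$ form a directed set with
supremum $1$. For each of them $fBf=fMf$, by compactness of the unit ball
of $fMf$. So the norm closure $A$ of the union of these corners is
hereditary in $B$. It is weak$^*$ dense in $M$, and $E$ is the identity on
it. Lemma \ref{expLem} applies.
\end{proof}

\section{Circuits}\label{S:circuits}

The proof of (ii) rests on a system of constraints on Hilbert space
contractions, which we study first on its own.

A \emph{pointed space} is a finite-dimensional Hilbert space with a
distinguished unit vector $\vac$, the vacuum. The vacuum of a tensor
product is $\vac\otimes\vac$, and operators between pointed spaces are
required to preserve the vacuum. We write $H^+=\C\vac\oplus H$, and $[z]$
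for the operator $1\oplus z$ on $\C^+$.

\begin{defn}
\emph{Blocks} on pointed spaces are formed by the following rules.
\begin{enumerate}
\item[B1.] On each pointed space there is an \emph{idle} block, and a
block for each unitary. On $\C^+$ there is also a block called the
\emph{slot}.
\item[B2.] Blocks $\bB_1,\dots,\bB_k$ on $H$ form a \emph{series} block on
$H$.
\item[B3.] Blocks $\bB_1,\bB_2$ on $H_1,H_2$, together with an isometry
$W:H\to H_1\otimes H_2$, form a \emph{parallel} block on $H$.
\end{enumerate}
A \emph{valuation} of a block assigns a contraction $\val\bB$ to it and to
each occurrence of a block within it, subject to three conditions.
\begin{enumerate}
\item[V1.] An idle block has value $1$, and a unitary is its own value.
\item[V2.] For a series block $\bB$ there are isometries $J_0,\dots,J_k$ of
$H$ into some Hilbert space such that $J_j^*J_{j-1}=\val\bB_j$ and
$J_k^*J_0=\val\bB$.
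\item[V3.] For a parallel block,
$\val\bB=W^*(\val\bB_1\otimes\val\bB_2)W$.
\end{enumerate}
\end{defn}

The value of a series block is not determined by those of its
constituents. We do have $J_{j-1}\xi=J_j(\val\bB_j)\xi$ for every $\xi$
whose norm is preserved by $\val\bB_j$. The point of the next result is
that it holds however the remaining freedom is used.

\begin{prop}\label{ampProp}
For every $\eta>0$ there are a block $\bA$ on $\C^+$ and a number
$0<\delta\le1/4$ with the following property. If a valuation gives the same
value $[z]$ to every slot of $\bA$, and $\val\bA=[w]$, then
\begin{enumerate}
\item[(a)] $|w|\ge1-\eta$;
\item[(b)] $|w+1|\le\eta$ if $|z-1|\le\delta$;
\item[(c)] $|w-1|\le\eta$ if $|z|\ge1-\delta$ and $\re z\le1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $m\ge2$ and a small $\eps>0$. The constants in $O(\cdot)$
depend only on $m$. By Hilbert's inequality, the Hermitian $m\times m$
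matrix
$$
G_{ss}=1,\qquad G_{st}=\frac{i}{\pi(t-s)}\quad(s\ne t)
$$
satisfies $0\le G\le2$. Choose unit vectors $g_1,\dots,g_m\in\C^m$ with
$\ip{g_s}{g_t}=G_{st}$. On $H=(\C^m\oplus\C f)^+$, where $f$ is a unit
vector, consider the unitaries $U_t=\exp\eps(fg_t^*-g_tf^*)$.

Let $\mathsf Z$ be the parallel block formed from the idle block on
$(\C^m)^+$ and a slot, using the isometry that sends $v\in\C^m$ to
$v\otimes\vac$ and $f$ to $\vac\otimes1$. Its value fixes $(\C^m)^+$ and
multiplies $f$ by $z$. Let $\mathsf L$ be the series block
$U_1,\mathsf Z,U_2,\mathsf Z,\dots,U_m,\mathsf Z$, and let
$J_0,\dots,J_{2m}$ be as in V2. Write $F_t$ for the restriction of
$J_{2t-2}$ to $\C^m$, and put $b_t=J_{2t-2}f$. Thus $b_t$ is a unit vector
and $b_t^*F_t=0$. We have $J_{2t-1}=J_{2t-2}U_t^{-1}$, and $J_{2t}$ agrees
with $J_{2t-1}$ on $\C^m$. Hence
\begin{align}
F_{t+1}&=F_t-\eps b_tg_t^*-\tfrac12\eps^2F_tg_tg_t^*+O(\eps^3),
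\label{stepEq}\\
\ip{b_{t+1}}{b_t}&=z+O(\eps).\label{overlapEq}
\end{align}
From (\ref{stepEq}) we get
$b_t^*F_1=b_t^*(F_1-F_t)=\eps\sum_{s<t}\ip{b_t}{b_s}g_s^*+O(\eps^2)$.
Summing $(F_{t+1}-F_t)^*F_1$ over $t$ then gives
$$
F_{m+1}^*F_1=1-\eps^2\Bigl(\tfrac12\sum_tg_tg_t^*
+\sum_{s<t}\ip{b_t}{b_s}g_tg_s^*\Bigr)+O(\eps^3).
$$

Now put $\mathsf L$ in parallel with the idle block on $(\C^m)^+$, using
the isometry on $\C^+$ that sends $1$ to $m^{-1/2}\sum e_j\otimes e_j$,
where $(e_j)$ is the standard basis of $\C^m$. The resulting block
$\mathsf Y$ has value $[y]$, where
$$
y=\frac1m\tr F_{m+1}^*F_1=1-\eps^2\tau+O(\eps^3),\qquad
\tau=\frac12+\frac i{\pi m}\sum_{s<t}\frac{\ip{b_t}{b_s}}{t-s}.
$$
If $\Gamma$ is the Gram matrix of $b_1,\dots,b_m$, then
$2m\re\tau=\tr\Gamma G$ and $\tr\Gamma=m$. So in every valuation
\begin{equation}\label{reEq}
0\le\re\tau\le1.
\end{equation}
Suppose that $|z|\ge1-\delta$, and put $\zeta=z/|z|$. By
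(\ref{overlapEq}), $\|b_t-\zeta b_{t+1}\|^2\le2\delta+O(\eps)$, and
therefore
\begin{equation}\label{tauEq}
\tau=\frac12+\frac i\pi\Phi(\zeta)+O(\sqrt{\delta+\eps}),\qquad
\Phi(\zeta)=\sum_{k=1}^{m-1}\Bigl(1-\frac km\Bigr)\frac{\zeta^k}k .
\end{equation}
Here $\lambda=\Phi(1)\ge\log m-1$. Summation by parts gives
$|\Phi(\zeta)|\le2/|1-\zeta|$, and this is at most $3$ in case (c), where
$\re\zeta\le2/3$.

Finally, take a large integer $L$ and put $\eps^2=\pi^2/(\lambda L)$. Form
$\bA$ from $L$ copies of $\mathsf Y$ by repeated use of B3 with the
isometry $1\mapsto1\otimes1$ of $\C^+$. Then $w$ is the product of the $L$
numbers $y$, so that
$$
w=\exp\Bigl(-\frac{\pi^2}\lambda\,\bar\tau+O(\eps)\Bigr),
$$
where $\bar\tau$ is the average of the corresponding numbers $\tau$. By
(\ref{reEq}), $|w|\ge e^{-\pi^2/\lambda}-O(\eps)$. By (\ref{tauEq}), the
exponent differs by $O(\sqrt{\delta+\eps})$ from $-\pi^2/2\lambda-i\pi$ in
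case (b), and from a number of modulus at most $2\pi^2/\lambda$ in case
(c). Choose $m$ large, and then $L$ large and $\delta$ small.
\end{proof}

Fix blocks $\bA_0,\bA_1,\dots$ as in Proposition \ref{ampProp}, with
constants $\eta_n,\delta_n$ chosen successively so that $\eta_0=1/4$ and
$\eta_{n+1}=\delta_n$. Let $\Sigma$ be the space of sequences of signs
$x=(x_0,x_1,\dots)$, with the fair coin-tossing measure $\mathbb P$.

\begin{prop}\label{nogoProp}
There is no sequence of measurable functions $w_n:\Sigma\to\C$ such that
$w_n$ depends only on $x_{n+1},x_{n+2},\dots$ and, for almost every $x$,
the block $\bA_n$ has a valuation with value $[w_n(x)]$ in which every slot
has value $[x_{n+1}w_{n+1}(x)]$.
\end{prop}

\begin{proof}
Suppose there is one. By (a), $|w_{n+1}|\ge1-\delta_n$ almost everywhere.
Let $Y_n$ be the set where $w_n$ is not within $\eta_n$ of either $1$ or
$-1$, and off $Y_n$ let $\sigma_n$ be the sign to which $w_n$ is close. By
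(b) and (c), up to null sets,
$$
Y_n\subseteq Y_{n+1}\cap\{\re(x_{n+1}w_{n+1})>1/2\},
$$
and $\sigma_n=-x_{n+1}\sigma_{n+1}$ off $Y_{n+1}$. Both $Y_{n+1}$ and
$w_{n+1}$ are independent of $x_{n+1}$, so
$\mathbb P(Y_n)\le\frac12\mathbb P(Y_{n+1})$. Hence every $Y_n$ is null.

It follows that $\sigma_0=(-1)^nx_1\cdots x_n\sigma_n$, where $\sigma_n$ is
independent of $x_0,\dots,x_n$. Thus $\sigma_0$ is orthogonal to every
function of $x_0,\dots,x_{n-1}$, for every $n$. This is impossible, as
$|\sigma_0|=1$.
\end{proof}

\section{The semigroup of a circuit}\label{S:semigroup}

For $x\in\Sigma$, let $\bG_n$ be the series block formed from the unitary
$[x_n]$ and $\bA_n$, in which every slot has been filled with a copy of
$\bG_{n+1}$. We now draw the infinite circuit $\bG_0$ in the unit square.

The drawing consists of wires and nodes. A \emph{wire} is a polygonal arc
with dyadic corners whose segments run leftwards or upwards, and it carries
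a pointed space. A \emph{node} is a point where wires end and begin. It
carries an isometry or a coisometry from the tensor product of the arriving
spaces to that of the departing ones.

Each block on $H$ occupies an open dyadic square. One wire enters the
square at the midpoint of its right side and one leaves at the midpoint of
its top, both carrying $H$. For an idle block these are the same wire, and
for a unitary they meet at a node carrying that unitary. The constituents
of any other block occupy smaller squares in the interior, as follows.
\begin{itemize}
\item In a series block each $\bB_{j+1}$ lies above and to the left of
$\bB_j$, and they are connected in order.
\item In a parallel block $\bB_2$ lies above and to the right of $\bB_1$.
The entering wire is split by a node $W$ below and to the right of $\bB_2$.
The wires leaving $\bB_1$ and $\bB_2$ are joined by a node $W^*$ above and
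to the left of $\bB_2$.
\end{itemize}
The constituents can be made as small as we please. We draw all $\nu_n$
copies of $\bG_n$ as translates of one drawing, of side $h_n$. Let $D_n$ be
the product of the dimensions of all wires not contained in a copy of
$\bG_{n+1}$. Neither $\nu_n$ nor $D_n$ depends on the sizes, so we can
arrange that
\begin{equation}\label{sizeEq}
\nu_nh_nD_n\le2^{-n},\qquad n\ge1.
\end{equation}
The result is called the \emph{picture at $x$}. Only the operators at the
nodes $[x_n]$ depend on $x$.

Let $Z\subseteq[0,1]$ be the closure of the set consisting of $0$, $1$ and
the coordinates of all nodes and all corners and ends of wires. By
(\ref{sizeEq}), $Z$ is null. A \emph{cell} is a product of two components
of $[0,1]\setminus Z$. The cells form a countable set, partially ordered
coordinatewise. A point is \emph{generic} if it lies in a cell and has no
dyadic coordinate, and we write $c(u)$ for the cell of such a point $u$.

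A horizontal or vertical line with coordinate $y\notin Z$ misses all copies
of $\bG_n$ for large $n$, so it crosses only finitely many wires. Let
$D(y)$ be the product of the dimensions of the wires crossed by these two
lines, taken separately and then maximized. If both lines miss all copies
of $\bG_{n+1}$, then $D(y)\le D_n$. So (\ref{sizeEq}) implies
\begin{equation}\label{intEq}
\int_0^1D(y)\,dy<\infty.
\end{equation}

A \emph{staircase} is a polygonal path with generic vertices whose segments
run rightwards or upwards. A staircase $\gamma$ crosses each wire at most
once, and we write $H(\gamma)$ for the tensor product of the spaces on the
wires it crosses. Suppose that $\gamma'$ runs above $\gamma$, with the same
endpoints, and that only finitely many nodes lie between them. Composing
the operators at those nodes gives a contraction
$H(\gamma)\to H(\gamma')$. These contractions respect composition and the
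concatenation of staircases.

For generic $u\le v$, let $\gamma_-(u,v)$ and $\gamma_+(u,v)$ be the lower
and upper staircases bounding the rectangle $[u,v]$. We define a subspace
$X_x(u,v)$ of $H(\gamma_-(u,v))$. If the rectangle contains finitely many
nodes, it consists of the vectors whose norm is preserved by the
contraction into $H(\gamma_+(u,v))$. Otherwise it is $\C\vac$.

For $u\le r\le v$ there is a natural isometry
$$
\Delta:X_x(u,v)\to X_x(u,r)\otimes X_x(r,v).
$$
If there are infinitely many nodes in $[u,v]$, it sends $\vac$ to
$\vac\otimes\vac$. Otherwise it carries a vector to the staircase
$\gamma_-(u,r)\gamma_-(r,v)$. The image lies in the stated space because
the subspace on which a tensor product of two contractions is isometric is
the tensor product of their isometric subspaces. The maps $\Delta$ are
coassociative. All of this depends on the points only through their cells,
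so we may write $X_x(u,c)$ for a cell $c\ge c(u)$. Note that
$X_x(u,c(u))=\C$.

Let $\Omega=[0,1)^2\times\Sigma$, with the product measure. For
$\omega=(u,x)$ put $\omega+t=(u+t\bmod1,x)$. We discard null sets without
comment. Put $X(\omega,t)=X_x(u,u+t)$ if $u+t\in[0,1)^2$. Otherwise put
$X(\omega,t)=\C\vac$, again with $\Delta\vac=\vac\otimes\vac$. Define
$$
F(\omega)=\C_\infty\oplus\bigoplus_{c\ge c(u)}X_x(u,c),
$$
where $\C_\infty$ is a copy of $\C$, and define contractions
$$
V(\omega,t):F(\omega)\to X(\omega,t)\otimes F(\omega+t)
$$
summand by summand. On the summand $c$, $V(\omega,t)$ is $\Delta$ if
$u+t\in[0,1)^2$ and $c(u+t)\le c$, and is zero otherwise. On $\C_\infty$ it
is $1\mapsto\vac\otimes1$. Coassociativity gives
\begin{equation}\label{cocycleEq}
(1\otimes V(\omega+s,t))V(\omega,s)=(\Delta\otimes1)V(\omega,s+t).
\end{equation}

Write $\omega\sim\omega'$ if $u'-u$ has dyadic coordinates and $x'$ differs
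from $x$ in finitely many places. In terms of binary digits and signs this
is tail equivalence. Its von Neumann algebra \cite{FM77} is therefore $R$,
with $L^\infty(\Omega)$ as a maximal abelian subalgebra.

Let $M$ be the algebra of measurable kernels
$a(\omega,\omega'):F(\omega')\to F(\omega)$, $\omega\sim\omega'$, that act
with essentially bounded norm on the spaces
$\bigoplus_{\omega'\sim\omega}F(\omega')$. It is an amplification of $R$,
with trace $\operatorname{Tr}a=\int\tr a(\omega,\omega)\,d\omega$. Let
$P_c$ and $P_\infty$ be the diagonal projections onto the summands of
$F(\omega)$. If $v\in c$, then $\dim X_x(u,c)\le D(u_2)D(v_1)$. So by
(\ref{intEq}),
\begin{equation}\label{finiteEq}
\operatorname{Tr}P_c<\infty,\qquad\operatorname{Tr}P_\infty=1.
\end{equation}

For $\omega\sim\omega'$, write $\omega\sim_t\omega'$ if either
$\omega=\omega'$ or the following holds: $[u,u+t]$ lies in a dyadic square
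$Q\subseteq(0,1)^2$ such that $Q'=Q+u'-u$ is a dyadic square, and the
picture at $x$ in $Q$ translates to the picture at $x'$ in $Q'$.

Two dyadic squares that meet are nested. Passing to the smaller of two such
squares shows that $\sim_t$ is transitive. Passing to the larger shows that
\begin{equation}\label{simEq}
\omega\sim_{s+t}\omega'\iff
\omega\sim_s\omega'\ \text{ and }\ \omega+s\sim_t\omega'+s.
\end{equation}
When $\omega\sim_t\omega'$, translation identifies $X(\omega,t)$ with
$X(\omega',t)$, compatibly with $\Delta$. We may therefore define
\begin{equation}\label{SEq}
S_t(a)(\omega,\omega')=
V(\omega,t)^*\bigl(1\otimes a(\omega+t,\omega'+t)\bigr)V(\omega',t)
\quad\text{if }\omega\sim_t\omega',
\end{equation}
and $S_t(a)(\omega,\omega')=0$ otherwise.

\begin{prop}\label{SProp}
$S$ is a CP-semigroup on $M$. It satisfies $S_t(P_\infty)=P_\infty$ and
$S_t(P_caP_{c'})=P_cS_t(a)P_{c'}$, where $c$ and $c'$ are cells or
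$\infty$.
\end{prop}

\begin{proof}
The map $S_t$ is a composition of four normal completely positive
contractions. These are a translation, the conditional expectation onto
the kernels supported by $\sim_t$, an amplification by spaces that are
constant on $\sim_t$-classes, and a compression. The semigroup law follows
from (\ref{cocycleEq}), (\ref{simEq}) and $\Delta^*\Delta=1$. The two
identities hold because $V(\omega,t)$ respects the summands and is
isometric on $\C_\infty$.

If $\omega\sim\omega'$ are generic and $t$ is small enough, then
$\omega\sim_t\omega'$, as one sees by taking $Q$ and $Q'$ inside cells.
Moreover $V(\omega,t)$ and $V(\omega',t)$ are then identity maps. In
particular $S_0=\id$. The predual of $M$ has a total set of functionals
$$
a\mapsto\int h(\omega)\ip{\xi(\omega)}
{a(\omega,\kappa\omega)\xi'(\kappa\omega)}\,d\omega,
$$
where $h$ is bounded, $\kappa$ is a dyadic translation combined with
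finitely many sign changes, and $\xi,\xi'$ are bounded sections of $F$ that
depend on $u$ only through its cell. Outside a set whose measure tends to
$0$ with $t$, replacing $a$ by $S_t(a)$ merely translates the inner product
in this integral by $t$. Translation is continuous in $L^1$, so
$S_t(a)\to a$ weak$^*$.
\end{proof}

\section{Nonexistence of dilations}\label{S:none}

Put $M_0=(1-P_\infty)M(1-P_\infty)$, which is invariant under $S$.

\begin{thm}\label{noneThm}
For every factor $N$, the semigroup $S\otimes\id$ on $M_0\otimes N$ has no
dilation.
\end{thm}

Suppose that $(B,\theta,p)$ is a dilation. We will extract from it the
valuations excluded by Proposition \ref{nogoProp}.

A \emph{chain} is a finite sequence $\alpha=(u_0\le\dots\le u_k)$ of
generic points, and we put $X_x(\alpha)=\bigotimes_jX_x(u_{j-1},u_j)$. The
vertices of a staircase $\gamma$ form a chain, with
$X_x(\gamma)=H(\gamma)$.

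\begin{lem}\label{KLem}
There is a set $\Lambda=(u_*+\mathbb Q^2)\cap(0,1)^2$ of generic points with
the following property. For chains $\alpha,\beta$ in $\Lambda$ with common
endpoints there are operators $K_x(\alpha,\beta):X_x(\beta)\to X_x(\alpha)$,
measurable in $x$, such that for almost every $x$:
\begin{enumerate}
\item[K1.] For the chains with given endpoints there are isometries
$J_\alpha$ of $X_x(\alpha)$ into one Hilbert space with
$K_x(\alpha,\beta)=J_\alpha^*J_\beta$.
\item[K2.] $K_x((u,r,v),(u,v))=\Delta$.
\item[K3.] $K_x(\alpha_1\alpha_2,\beta_1\beta_2)=
K_x(\alpha_1,\beta_1)\otimes K_x(\alpha_2,\beta_2)$, for chains
concatenated at the same point.
\item[K4.] Let $Q$ and $Q+d$ be dyadic squares, and let $g$ change finitely
many signs. Suppose that for all $y\in\Sigma$ the picture at $y$ in $Q$
translates to the picture at $gy$ in $Q+d$. Then
$K_{gx}(\alpha+d,\beta+d)=K_x(\alpha,\beta)$ for chains in $Q$.
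\end{enumerate}
\end{lem}

\begin{proof}
Identify $M_0$ with $M_0\otimes1$. Let $e\in M_0$ be the diagonal
projection onto the summand $X_x(u,c(u))=\C$. Then $eMe=R$, and we regard
$L^\infty(\Omega)$ as the diagonal of $eMe$.

By a \emph{section of degree $t$} we mean a bounded measurable function
$\psi(\omega)\in X(\omega,t)$ that vanishes unless $u+t\in[0,1)^2$. Let
$\hat\psi\in M_0e$ be the diagonal kernel that sends $1\in X_x(u,c(u))$ to
$\psi(\omega)$, placed in the summand $c(u+t)$ of $F(\omega)$. Put
$$
I_t(\psi)=\theta_t(e)\hat\psi\in B.
$$
For $f\in eMe$ we have
$I_t(\psi)^*\theta_t(f)I_t(\psi')=\hat\psi^*S_t(f)\hat\psi'$. By
(\ref{SEq}), this element has the kernel
\begin{equation}\label{kerEq}
1_{\omega\sim_t\omega'}\,\ip{\psi(\omega)}{\psi'(\omega')}\,
f(\omega+t,\omega'+t).
\end{equation}
In particular $I_t(\psi)^*I_t(\psi')=\ip\psi{\psi'}\in L^\infty(\Omega)$.

We need two intertwining relations. The first is
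\begin{equation}\label{intertwineEq}
\theta_t(f\otimes y)I_t(\psi)=I_t(\psi)\bigl(f(\cdot+t)\otimes y\bigr),
\qquad f\in L^\infty(\Omega),\quad y\in N.
\end{equation}
For the second, let $Q,d,g$ be as in K4. Let $k\in eMe$ be the partial
isometry that implements $\kappa(u,x)=(u+d,gx)$ on $Q\times\Sigma$. If
$\psi$ vanishes unless $[u,u+t]\subseteq Q$, then
\begin{equation}\label{covEq}
\theta_t(k)I_t(\psi)=I_t(\psi\circ\kappa^{-1})\,k.
\end{equation}
To verify either relation, call its two sides $Y_1$ and $Y_2$. By
(\ref{kerEq}), the four products $Y_i^*Y_j$ are equal. Their common value
is $|f(\cdot+t)|^2\|\psi(\cdot)\|^2\otimes y^*y$ in the first case. It is
$\|\psi(\cdot)\|^2$ in the second, where we use $\omega\sim_t\kappa\omega$.
Hence $Y_1=Y_2$.

Given steps $\alpha=(t_1,\dots,t_l)$ with partial sums $s_j$, and sections
$\psi_j$ of degree $t_j$, put
$$
I_\alpha(\psi)=\theta_{s_{l-1}}(I_{t_l}(\psi_l))\cdots
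\theta_{s_1}(I_{t_2}(\psi_2))\,I_{t_1}(\psi_1).
$$
By iteration, (\ref{intertwineEq}) and (\ref{covEq}) hold for $I_\alpha$,
with $t=s_l$. If $\beta$ has the same sum as $\alpha$, then
$I_\alpha(\psi)^*I_\beta(\psi')$ lies in $eBe=R\otimes N$, and it commutes
with $L^\infty(\Omega)\otimes N$. Since $N$ is a factor, it lies in
$L^\infty(\Omega)$.

By (\ref{intertwineEq}), multiplying $\psi_j$ by a function $f$ multiplies
$I_\alpha(\psi)$ on the right by $f(\cdot+s_{j-1})$. Fixing the cells of
all the points involved splits $\Omega$ into countably many pieces, and on
each piece the spaces have bounded dimension. It follows that there is a
measurable operator function $K_\omega(\alpha,\beta)$ such that
$$
\bigl(I_\alpha(\psi)^*I_\beta(\psi')\bigr)(\omega)=
\ip{\psi(\omega)}{K_\omega(\alpha,\beta)\psi'(\omega)},
$$
where $\psi(\omega)$ stands for $\bigotimes_j\psi_j(\omega+s_{j-1})$. Here
the steps $\alpha$ are identified with the chain they trace out from $u$.

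Relation (\ref{intertwineEq}) gives K3. Since $K_\omega(\alpha,\alpha)=1$
for a single step, it is $1$ for every $\alpha$. The matrices
$(K_\omega(\alpha_i,\alpha_j))$ are positive almost everywhere, which gives
K1. Relation (\ref{covEq}) gives K4.

For K2, observe that $S_t(e)$ is the diagonal projection onto the summand
$c(u+t)$. So (\ref{dilEq}) gives
$$
I_{(s,t)}(\psi_1,\psi_2)^*I_{s+t}(\psi)
=\hat\psi_1^*\,\theta_s(\hat\psi_2^*\theta_t(e))\,\hat\psi
=\hat\psi_1^*S_s(\hat\psi_2^*)\hat\psi .
$$
By (\ref{SEq}), the value of this function at $\omega$ is
$\ip{\psi_1(\omega)\otimes\psi_2(\omega+s)}{\Delta\psi(\omega)}$.

For rational steps we have obtained countably many assertions, each valid
for almost every $\omega$. By Fubini's theorem, almost every $u_*$ has the
required property.
\end{proof}

For each block $\bB$ in $\bG_0$, choose points $u_\bB,v_\bB\in\Lambda$ in
its square, near the lower left and upper right corners. We take them so
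close to the corners that $[u_\bB,v_\bB]$ contains all nodes and
constituents of $\bB$, the staircase $\gamma_-(\bB)=\gamma_-(u_\bB,v_\bB)$
crosses only the entering wire, and $\gamma_+(\bB)=\gamma_+(u_\bB,v_\bB)$
crosses only the leaving wire. For the various copies of $\bA_n$ we choose
translates of the same pair of points.

\begin{lem}\label{valLem}
For almost every $x$, the operators
$\val\bB=K_x(\gamma_+(\bB),\gamma_-(\bB))$ preserve the vacuum and satisfy
V1, V2 and V3.
\end{lem}

\begin{proof}
If $K_x(\alpha,\beta)$ is an isometry, then
$J_\beta=J_\alpha K_x(\alpha,\beta)$. So by K2, for any rectangle $[u,v]$,
\begin{equation}\label{flipEq}
J_{\gamma_+(u,v)}\Delta=J_{(u,v)}=J_{\gamma_-(u,v)}\Delta .
\end{equation}
Applying this to $\vac$ shows that $\val\bB$ preserves the vacuum.

If $[u,v]$ contains at most one node, the contraction
$C:H(\gamma_-)\to H(\gamma_+)$ is an isometry or a coisometry. Then
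(\ref{flipEq}) says that $J_{\gamma_-}=J_{\gamma_+}C$ or
$J_{\gamma_-}C^*=J_{\gamma_+}$, respectively. By K3 the same is true for
two staircases that differ only by going around opposite sides of such a
rectangle. Likewise, subdividing a segment of a staircase does not change
$J$.

The region between two staircases in $\Lambda$ with common endpoints can be
swept out by finitely many rectangles with corners in $\Lambda$. We
conclude that $J_\gamma=J_{\gamma'}$ if no node lies between $\gamma$ and
$\gamma'$. If exactly one node lies between them, then $J_\gamma$ and
$J_{\gamma'}$ are related by its operator as above. This proves V1.

Let $\bB$ be a series block. Extend $\gamma_\pm(\bB_j)$ to staircases
$\gamma_j^\pm$ from $u_\bB$ to $v_\bB$, using the same extension for both
signs. The added portions cross no wires, so K3 gives
$K_x(\gamma_j^+,\gamma_j^-)=\val\bB_j$. No node lies between $\gamma_j^+$
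and $\gamma_{j+1}^-$. Nor does any lie between $\gamma_-(\bB)$ and
$\gamma_1^-$, or between $\gamma_k^+$ and $\gamma_+(\bB)$. Thus V2 holds
with $J_0=J_{\gamma_1^-}$ and $J_j=J_{\gamma_j^+}$.

Let $\bB$ be a parallel block. Form staircases $\gamma^\pm$ from $u_\bB$ to
$v_\bB$ that run through $\gamma_\pm(\bB_1)$ and then $\gamma_\pm(\bB_2)$,
and that agree elsewhere. By K3,
$K_x(\gamma^+,\gamma^-)=\val\bB_1\otimes\val\bB_2$. Only the node $W$ lies
between $\gamma_-(\bB)$ and $\gamma^-$, and only the node $W^*$ lies
between $\gamma^+$ and $\gamma_+(\bB)$. Hence
$J_{\gamma_\pm(\bB)}=J_{\gamma^\pm}W$, and V3 follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noneThm}]
The pictures in the squares of the copies of $\bA_n$ are translates of one
another, and they do not involve $x_0,\dots,x_n$. By K4, all these copies
have the same value $[w_n(x)]$, and $w_n$ depends only on
$x_{n+1},x_{n+2},\dots$. By V1 and V2, each copy of $\bG_{n+1}$ has value
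$[x_{n+1}w_{n+1}(x)]$. These copies fill the slots of $\bA_n$, so
Proposition \ref{nogoProp} is contradicted.
\end{proof}

It remains to make the algebra finite and the semigroup unital.

\begin{proof}[Proof of Theorem \ref{mainThm}(ii)]
Let $\tau$ be the trace of $R$. Using (\ref{finiteEq}), choose nonzero
projections $q_c\in R$ with $\sum_c\tau(q_c)\operatorname{Tr}P_c<\infty$.
Then
$$
P=P_\infty\otimes1+\sum_cP_c\otimes q_c
$$
is a finite projection, so $M_1=P(M\otimes R)P$ is isomorphic to $R$. By
Proposition \ref{SProp}, $S\otimes\id$ restricts to a CP-semigroup $S'$ on
$M_1$.

For $a\in M_1$, define $f_a\in L^\infty(\Omega)$ by compressing $a$ to
$P_\infty\otimes1$, applying $\id\otimes\tau$, and taking the diagonal. The
map $a\mapsto f_a$ is normal, unital and completely positive. Put
$$
T_t(a)=S'_t(a)+f_a(\cdot+t)\,(P-S'_t(P)).
$$
The positive element $P-S'_t(P)$ is a diagonal kernel orthogonal to
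$P_\infty\otimes1$, and it tends weak$^*$ to $0$ as $t\to0$. We have
$f_{S'_t(a)}=f_a(\cdot+t)$. We also have $S'_s(fb)=f(\cdot+s)S'_s(b)$ for
scalar functions $f$ and diagonal kernels $b$. These facts show that $T$ is
a Markov semigroup on $M_1$. It satisfies
$T_t(P_\infty\otimes1)\ge P_\infty\otimes1$, and it agrees with $S'$ on the
corner $M_2$ of $M_1$ complementary to $P_\infty\otimes1$.

Suppose that $T\otimes\id$ on $M_1\otimes N\cong R\otimes N$ has a
dilation. By Lemma \ref{cornerLem}, so does $S'\otimes\id$ on
$M_2\otimes N$. Tensoring the dilation with $\mathcal B(\ell^2)$, we obtain
one for $S'\otimes\id$ on $M_2\otimes\mathcal B(\ell^2)\otimes N$.

Choose isometries $v_c\in R\otimes\mathcal B(\ell^2)$ with
$v_cv_c^*=q_c\otimes1$. Conjugation by $\sum_cP_c\otimes v_c$ maps
$M_0\otimes R\otimes\mathcal B(\ell^2)$ isomorphically onto
$M_2\otimes\mathcal B(\ell^2)$. By Proposition \ref{SProp} it intertwines
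the two semigroups. This contradicts Theorem \ref{noneThm} for the factor
$R\otimes\mathcal B(\ell^2)\otimes N$. The assertion about $C^*$-algebras
follows from Lemma \ref{expLem}.
\end{proof}

We close with the much simpler obstruction that arises for $C^*$-algebras.

\begin{rem}\label{cstarRem}
Let $Y=\{0,1,\frac12,\frac13,\dots\}$. Put $j(1/n)=(-1)^n/n$ and $j(0)=0$.
On the commutative $C^*$-algebra
$$
A=C(Y)\oplus C(Y\times\{\pm1\})\oplus C(Y\times\{\pm1\})\oplus C(Y\cup-Y),
$$
with elements $f=(f_0,f_1,f_2,f_3)$ and variables $y\in Y$, $\sigma=\pm1$,
define commuting completely positive contractions by
\begin{align*}
\phi(f)&=\Bigl(\tfrac12\textstyle\sum_\sigma f_1(y,\sigma),\ 0,\
f_3(\sigma j(y)),\ 0\Bigr),\\
\psi(f)&=\Bigl(\tfrac12\textstyle\sum_\sigma f_2(y,\sigma),\
f_3(\sigma y),\ 0,\ 0\Bigr).
\end{align*}
Suppose that $\alpha,\beta$ are commuting endomorphisms of a $C^*$-algebra
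containing $A$, and that $E$ is a conditional expectation onto $A$ with
$E\alpha=\phi E$ and $E\beta=\psi E$. Put $a=(0,\sigma,0,0)$,
$b=(0,0,\sigma,0)$, $d_n=(1_{\{1/n\}},0,0,0)$ and
$c_n=(0,0,0,1_{\{1/n\}}-1_{\{-1/n\}})$. Then
$$
d_n\phi(a^2)=d_n\psi(b^2)=\phi\psi(c_n^2)=\phi(a\psi(c_n))
=(-1)^n\psi(b\phi(c_n))=d_n .
$$
So $\alpha(a)d_n$, $\alpha\beta(c_n)$ and $(-1)^n\beta(b)d_n$ agree modulo
null vectors of the form $(\xi,\xi')\mapsto E(\xi^*\xi')$. The first
component of $E(\alpha(a)\beta(b))$ therefore takes the value $(-1)^n$ at
$1/n$, which contradicts its continuity.
\end{rem}

\subsection*{Concluding Remarks}
One-parameter dilations were constructed by Bhat \cite{Bha96}, Bhat and
Skeide \cite{BS00}, Muhly and Solel \cite{MS02} and Arveson \cite{Arv03},
among others. The discrete two-parameter theorem is due to Bhat
\cite{Bha98} for $\mathcal B(H)$ and to Solel \cite{Sol06} in general. The
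closest earlier results are those of Shalit, who dilated strongly commuting
pairs of Markov semigroups on von Neumann algebras \cite{Sha08}, and
strongly commuting pairs of contractive semigroups on $\mathcal B(H)$
\cite{Sha11}. The second paper also proceeds from discrete dilations,
following an idea of Ptak \cite{Pta85}. Theorem \ref{mainThm} shows that
strong commutativity can be dropped for $\mathcal B(H)$, and that it cannot
be dropped for general algebras.

The earlier counterexamples for von Neumann algebras known to us
\cite{ShSo09,SS11,SS23} have three parameters and are already visible in
discrete time. By Solel's theorem, no two-parameter example can be of that
kind. We have borrowed several ideas from this work. The spaces $X_x(u,v)$
form an inhomogeneous subproduct system, and the passage from them to $S$
adapts the Fock space construction of Shalit and Solel \cite{ShSo09}. The
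operators $K_x$ are inner products in the superproduct system that Shalit
and Skeide \cite{SS23} attach to a dilation. Proposition \ref{ampProp}
exploits the classical unboundedness of triangular truncation. The last
step of Proposition \ref{nogoProp} is the mechanism of Tsirelson's equation
without strong solutions \cite{Tsi75}.

Under his hypothesis Shalit obtains more than existence: his dilations of
semigroups on $\mathcal B(H)$ are minimal and act on type I factors. We have
not proved that the algebra $B$ of Theorem \ref{mainThm}(i) can be chosen to
be a factor. Nor do we know whether every CP-semigroup on a diffuse
commutative von Neumann algebra has a dilation.

\end{document}
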